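\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bfD}{{\mathbf D}}
\newcommand{\scrA}{{\mathscr A}}
\newcommand{\scrE}{{\mathscr E}}
\newcommand{\scrF}{{\mathscr F}}
\newcommand{\scrI}{{\mathscr I}}
\newcommand{\scrO}{{\mathscr O}}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Varieties with Euler characteristic one]{Varieties with holomorphic Euler characteristic one and simple Albanese variety}
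\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the varieties of maximal Albanese dimension $n\geq 3$ with holomorphic Euler characteristic one and simple Albanese variety which acquire no irrational pencil after an isogeny. There are exactly four types, with Albanese map of degree one, two, three and four. The proof rests on the Fourier-Mukai transform, a symmetry of the multiplication table of the Albanese cover and a count of one-dimensional ideals in its fibers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ whose Albanese map $a: X\to A=\Alb(X)$ is generically finite onto its image. By the generic vanishing theorem of Green and Lazarsfeld~\cite{GL1} one has $\chi(\omega_X)\geq 0$. The varieties with
\[
 \chi(\omega_X)\;=\;1
\]
are the analogs of curves of genus two, and their classification is a long-standing problem. Two examples are classical in every dimension: resolutions of theta divisors, and double covers of principally polarized abelian varieties branched along a member of $|2\Theta|$.

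To describe two more, let $L$ be an ample line bundle on an abelian variety $B$ with $\delta=h^0(L)\in\{2,3\}$. The group $G\simeq(\bbZ/\delta)^2$ of translations preserving $L$ acts projectively on $H^0(B,L)$. In a suitable basis $(x_j)_{j\in \bbZ/\delta}$ its generators act by $x_j\mapsto x_{j+1}$ and $x_j\mapsto \zeta^jx_j$, where $\zeta=e^{2\pi i/\delta}$. Let them act on a second copy of $\bbP^{\delta-1}$ by $w_j\mapsto w_{j+1}$ and $w_j\mapsto\zeta^{-j}w_j$. If the form
\[
 F\;=\;
 \begin{cases}
 \;w_0^4+w_1^4+t\,w_0^2w_1^2 & \textnormal{for $\delta=2$},\\
 \;w_0^3+w_1^3+w_2^3+t\,w_0w_1w_2 & \textnormal{for $\delta=3$}
 \end{cases}
 \qquad (t\in\bbC)
\]
is nonsingular, then its gradient is an equivariant endomorphism of $\bbP^{\delta-1}$ of degree $\delta+1$. We put
\[
 X(L,F)\;=\;\bigl\{(b,w)\in (B\setminus\Bs|L|)\times\bbP^{\delta-1}\;\big|\;[x(b)]=[\nabla F(w)]\bigr\}\big/\,G .
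\]
We call $X$ {\em pencil-free} if there is no isogeny $\tilde A\to A$ for which $X\times_A\tilde A$ maps onto a curve of positive genus. The main result of this paper is that under this condition the above list of examples is complete:

\begin{thm}\label{thm:main}
Let $X$ be a pencil-free smooth projective variety of dimension $n\geq 3$, with generically finite Albanese map and simple Albanese variety. If $\chi(\omega_X)=1$, then $X$ is birational to one of the following:
\begin{enumerate}
\item[(a)] the theta divisor of a principally polarized abelian variety,
\item[(b)] a double cover of a principally polarized abelian variety $(A,\Theta)$ given by $y^2=s$, where $s\in H^0(A,\scrO_A(2\Theta))$ has a reduced divisor,
\item[(c)] a triple cover $X(L,F)$ with $h^0(L)=2$,
\item[(d)] a quadruple cover $X(L,F)$ with $h^0(L)=3$.
\end{enumerate}
In particular, the Albanese map has degree at most four onto its image.
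\end{thm}

If the irregularity $q=\dim A$ exceeds $n$, then one is in case (a) by results of Hacon and Pardini~\cite{HP1}, Barja, Lahoz, Naranjo and Pareschi~\cite{BLNP} and Lazarsfeld and Popa~\cite{LP}; for non-simple Albanese varieties of large dimension see~\cite{HP2,JLT}. What is new is the case $q=n$. It was singled out in~\cite[sect.~1]{BLNP} in connection with the bicanonical map, where the possibility of examples other than (b) is left open; see also~\cite{Zhang}. We know of no earlier classification in this case for any $n\geq 3$, and of no bound for the degree that is independent of $n$. The converse of the theorem holds without any genericity assumption on the parameters:

\begin{thm}\label{thm:converse}
If the abelian variety in \textnormal{(a) -- (d)} is simple and $n\geq 3$, then the resulting variety is irreducible, and its smooth projective models satisfy all the hypotheses of theorem~\ref{thm:main}, including $\chi(\omega_X)=1$.
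\end{thm}

For $n=2$ the varieties in (c) and (d) are the surfaces with $p_g=q=2$ of Chen and Hacon~\cite{CH} and of Penegini and Polizzi~\cite{PP3,PP4}. Their description by the above equations is due to Alessandro and Catanese~\cite{AC}, and we have only carried it over to higher dimension. Surfaces with $p_g=q=2$ and $K^2\in\{5,6\}$ have been classified by Du, Jiang and Zhang~\cite{DJZ}. Our argument needs $n\geq 3$ and gives nothing new for surfaces. Nor do we classify the varieties that fail to be pencil-free; this hypothesis is used only in proposition~\ref{prop:nojump}.

\medskip

The proof starts as in~\cite{CH}. We write $a_*\omega_X=\scrO_A\oplus\scrF$ and show in section~\ref{sec:reduction} that $\scrF$ is the Fourier-Mukai transform of a line bundle. The Albanese cover is then encoded by a single tensor
\[
 c:\quad \Sym^2H\;\longrightarrow\;H\otimes H,\qquad H=H^0(B,L),
\]
where $L$ is an ample line bundle on the dual $B$ of $A$, a priori of arbitrary degree. The Fourier-Mukai transform turns convolution into tensor product, so the alternating convolution square of $\scrF$ vanishes. In section~\ref{sec:symmetry} we use a concrete form of this fact to see that $c$ takes values in symmetric tensors. The heart of the paper is section~\ref{sec:bound}. By the symmetry of $c$, certain one-dimensional ideals in the fibers of the cover give rise to complete pencils of divisors, and each algebraic equivalence class accounts for at most four of them. If $h^0(L)\geq 4$, a dimension count produces uncountably many. So $h^0(L)\leq 3$, and in section~\ref{sec:equations} we read off the equations.

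\section{Reduction to a multiplication table}\label{sec:reduction}

Until the end of section~\ref{subsec:proofmain} we assume that $X$ is as in theorem~\ref{thm:main}. Projective spaces and bundles parametrize lines.

\subsection{Generic vanishing}\label{subsec:gv}

For a coherent sheaf $\scrF$ on an abelian variety $A$ put
\[
 V^i(\scrF)\;=\;\{\eta\in\Pic^0(A)\mid H^i(A,\scrF\otimes\eta)\neq 0\}
 \quad\textnormal{and}\quad
 \bfD\scrF\;=\;R\mathscr{H}om(\scrF,\scrO_A),
\]
and denote by $R\Phi$ the Fourier-Mukai transform~\cite{Mukai}. We use the following facts.\smallskip
\begin{itemize}
\item If $a:X\to A$ is generically finite with $X$ smooth and projective, then $R^ia_*\omega_X=0$ for $i>0$, and $V^i(a_*\omega_X)$ is a finite union of torsion translates of abelian subvarieties of codimension at least $i$~\cite{GL1,GL2,Simpson}.\smallskip
\item If $V^i(\scrF)$ has codimension at least $i$ for all $i$, then $R\Phi(\bfD\scrF)[\dim A]$ is a sheaf of rank $\chi(\scrF)$. It is torsion-free if the codimension exceeds $i$ for all $i>0$; see~\cite{PaPo} or~\cite[th.~2.2 and 2.6]{BLNP}.\smallskip
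\end{itemize}
Our $A$ is simple, so for $i>0$ the set $V^i(a_*\omega_X)$ consists of finitely many torsion points. By~\cite[prop.~3.1]{BLNP} this finiteness, together with $\chi(\omega_X)=1$ and $q>n$, implies that $a$ maps $X$ birationally onto a theta divisor. Hence from now on we assume $q=n$, so that $a$ is surjective. The trace map and Grothendieck duality give
\[
 a_*\omega_X\;=\;\scrO_A\oplus\scrF
 \quad\textnormal{and}\quad
 Ra_*\scrO_X\;=\;\scrO_A\oplus\bfD\scrF,
\]
where $\scrF$ is torsion-free with $\chi(\scrF)=1$. Since $a^*$ is injective on $\Pic^0(A)$, we have $V^n(\scrF)=\varnothing$. So the transform of $\bfD\scrF$ is torsion-free of rank one, and by base change it is locally free away from finitely many torsion points. Thus
\begin{equation}\label{eq:transform}
 R\Phi(\bfD\scrF)[n]\;\simeq\;\scrI_Z\otimes L
\end{equation}
for a line bundle $L$ on $B=\Pic^0(A)$ and a finite subscheme $Z\subset B$ supported in torsion points.

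\subsection{Irrational pencils}

For surfaces the subscheme $Z$ is the main source of difficulty. In higher dimension it is controlled by a lifting argument in the style of Horrocks~\cite{Horrocks}:

\begin{prop}\label{prop:nojump}
The subscheme $Z$ is empty.
\end{prop}

{\em Proof.} Suppose that $Z$ has length $\ell\geq 1$. Choose an isogeny $\tilde A\to A$ such that the kernel $\Gamma$ of $\Pic^0(A)\to\Pic^0(\tilde A)$ contains the support of $Z$. The variety $\tilde X=X\times_A\tilde A$ is connected because $a$ is the Albanese map. By~\eqref{eq:transform} and base change its irregularity is $n+u$, where
\[
 u\;=\;\sum_{\eta\in\Gamma}h^1(\bfD\scrF\otimes\eta)\;=\;\sum_{\eta\in \Gamma}\dim\Tor_{n-1}(\scrI_Z,\bbC(\eta)).
\]
At a point of $Z$ the ideal $\scrI_Z$ has projective dimension $n-1$, so $u\geq 1$. If $\ell=1$, then $u=1$. In this case $\Alb(\tilde X)$ is isogenous to the product of $A$ and an elliptic curve, contrary to the assumption that $X$ is pencil-free.

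Now let $\ell\geq 2$. Let $R$ and $R_0=R/(t_1,\dots,t_u)$ be the completed local rings of $\Pic^0(\tilde X)$ and $\Pic^0(\tilde A)$ at the origin. Over $R$ the cohomology of the Poincar\'e bundle of $\tilde X$ is computed by a complex $E$ of finite free modules in degrees $0,\dots,n$. By~\eqref{eq:transform} the complex $E\otimes R_0$ has cohomology only in degree $n$, equal to
\[
 P_0\;=\;\bbC\oplus\bigoplus_{\eta\in\Gamma}I_\eta ,
\]
where the $I_\eta\subseteq R_0$ are ideals whose colengths add up to $\ell$. By Nakayama's lemma $E$ also has cohomology only in degree $n$, and $P=H^n(E)$ satisfies $P\otimes^L_RR_0\simeq P_0$. Since $n\geq 3$, we get
\[
 \Ext^1_R(P,R_0)\;=\;\Ext^1_{R_0}(\bbC,R_0)\oplus\bigoplus_{\eta\in\Gamma}\Ext^2_{R_0}(R_0/I_\eta,R_0)\;=\;0.
\]
So the obvious map $\varphi_0:P_0\to R_0^\Gamma$ lifts successively modulo all powers of $(t_1,\dots,t_u)$, and hence to a map $\varphi:P\to R^\Gamma$. The kernel and the cokernel of $\varphi_0$ have length $1$ and $\ell$. It follows that the kernel $K$ and the cokernel $Q$ of $\varphi$ are finite modules over $\bbC[[t_1,\dots,t_u]]$, with
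\[
 \operatorname{rank}Q-\operatorname{rank}K\;=\;\ell-1\;>\;0.
\]
Let $\mathfrak p$ be a prime in the support of $Q$ with $\dim R/\mathfrak p=u$. Then $R_{\mathfrak p}$ is regular of dimension $n$, and the modules $K_{\mathfrak p}$ and $Q_{\mathfrak p}\neq0$ have finite length. So $P_{\mathfrak p}$ has depth at most one and therefore projective dimension at least $n-1$, which gives
\[
 H^1(E\otimes k(\mathfrak p))\;=\;\Tor_{n-1}(P,k(\mathfrak p))\;\neq\;0.
\]
Hence the locus $\{\beta\in\Pic^0(\tilde X)\mid H^1(\tilde X,\beta)\neq0\}$ has positive dimension. Any positive-dimensional component of this locus comes from a map onto a curve of positive genus~\cite[th.~0.1]{GL2}, so again $X$ is not pencil-free. \qed

\subsection{The structure tensor}\label{subsec:tensor}

By Fourier inversion, $\bfD\scrF$ is the transform of $L$ up to the sign of $A$. At the generic point it is nonzero and concentrated in degree zero. So all twists of $L$ by $\Pic^0(B)$ have sections, which means that $L$ is ample. Put
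\[
 H\;=\;H^0(B,L),\qquad \delta\;=\;\dim H,
\]
and let $G\subset B$ be the group of translations preserving $L$. It has order $\delta^2$, and $H$ is the unique irreducible representation of weight one of the theta group of $L$~\cite[ch.~6]{BL}. It follows that $\scrE=\bfD\scrF$ is a vector bundle of rank $\delta$, namely the sheaf of functions of trace zero in $a_*\scrO_X$. In particular
\[
 \deg(a)\;=\;\delta+1 .
\]
By~\cite[prop.~3.11]{Mukai} we may identify $A$ with $B/G$ so that the pullback of $\scrE$ to $B$ is a sum of $\delta$ copies of $L^{-1}$. The multiplicity space is a representation of weight one of the theta group, hence isomorphic to $H$. Consider the connected \'etale cover $Y=X\times_AB$ of $X$ with its projection $\pi:Y\to B$. We obtain $G$-equivariant isomorphisms
\begin{equation}\label{eq:pushforward}
 R\pi_*\scrO_Y\;\simeq\;\scrO_B\oplus(H\otimes L^{-1}),
 \qquad
 \pi_*\omega_Y\;\simeq\;(\pi_*\scrO_Y)^\vee\;\simeq\;\scrO_B\oplus(H^*\otimes L).
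\end{equation}
We omit $\pi^*$ from the notation. Each $f\in H$ gives two sections of $L$ on $Y$: its pullback $x_f$, and a section $y_f$ of trace zero. Each $p\in H^*$ gives a section $w_p$ of $\omega_Y\otimes L^{-1}$, which under the duality in~\eqref{eq:pushforward} is the functional with
\begin{equation}\label{eq:pairing}
 \langle w_p,1\rangle\;=\;0
 \quad\textnormal{and}\quad
 \langle w_p,y_f\rangle\;=\;p(f).
\end{equation}
The projection formula shows:

\begin{lem}\label{lem:sections}
The pullback $\Pic^0(B)\to\Pic^0(Y)$ is surjective, and we have
\begin{align*}
 H^0(Y,L)&\;=\;\{x_f+y_g\mid f,g\in H\},\\
 H^0(Y,\omega_Y\otimes L^{-1})&\;=\;\{w_p\mid p\in H^*\},\\
 H^0(Y,L\otimes\eta)&\;=\;H^0(B,L\otimes\eta)\quad\textnormal{\em for all nontrivial $\eta\in\Pic^0(B)$}.
\end{align*}
\end{lem}

Fix a basis $(e_j)$ of $H$ and write $x_j,y_j$ for the corresponding sections. By~\eqref{eq:pushforward} the product in $\pi_*\scrO_Y$ has a unique expression
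\begin{equation}\label{eq:table}
 y_f\,y_g\;=\;Q(f,g)+\sum_{i,l}c^{il}(f,g)\,x_i\,y_l
\end{equation}
with $Q(f,g)\in H^0(B,L^2)$ and constants $c^{il}(f,g)\in\bbC$. The map
\[
 c:\quad\Sym^2H\;\longrightarrow\;H\otimes H,\qquad c(f,g)\;=\;\sum_{i,l}c^{il}(f,g)\,e_i\otimes e_l
\]
is equivariant for the theta group. We call it the {\em structure tensor}.

\section{Symmetry of the structure tensor}\label{sec:symmetry}

The two factors of $H\otimes H$ play different roles in~\eqref{eq:table}: the first refers to the base of the cover, the second to its fibers. We now show that they can be interchanged.

\subsection{A parity property of theta functions}

After a translation we may assume that $L$ is symmetric and that $H$ has a classical basis of theta functions $e_j$ on $\bbC^n$, indexed by an abelian group $J$ of order $\delta$, with
\[
 e_j(-z)\;=\;e_{-j}(z).
\]
The theta group is generated by the scalars, the shifts $e_j\mapsto e_{j+k}$ for $k\in J$, and the operators $e_j\mapsto\psi(j)e_j$ for the characters $\psi$ of $J$; see~\cite[ch.~4 and 6]{BL}. The next lemma is a variant of the classical addition formula.

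\begin{lem}\label{lem:parity}
Any linear map $b:H\otimes H\to H^0(B,L^2)$ which is equivariant for the theta group of $L$ satisfies
\[
 b(e_j,e_k)(-z)\;=\;b(e_{-k},e_{-j})(z)\quad\textnormal{\em for all}\quad j,k\in J.
\]
\end{lem}

{\em Proof.} For each $u\in\bbC^n$ the formula
\[
 b_u(f,g)(z)\;=\;f(z+u)\,g(z-u)
\]
defines an equivariant map with the required property. So it suffices to show that the $b_u$ span the space of all equivariant maps. This space is $H^0(A,\scrE^\vee\otimes\scrE^\vee)$. The pullback of $\scrE^\vee\otimes\scrE^\vee$ to $B$ is a sum of $\delta^2$ copies of $L^2$, so there is no higher cohomology and
\[
 h^0(A,\scrE^\vee\otimes\scrE^\vee)\;=\;\delta^2\cdot h^0(B,L^2)/|G|\;=\;h^0(B,L^2).
\]
On the other hand, the span of the $b_u$ has the same dimension as the span of the functions $u\mapsto f(z+u)g(z-u)$ for varying $f,g,z$. The latter span is
\[
 \sum_{z\in B}H^0(t_z^*L)\cdot H^0(t_{-z}^*L)\;\subseteq\;H^0(B,L^2).
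\]
If a translation $t_k$ preserves $L^2$, then $2k\in G$ and hence $t_{-z+k}^*L\simeq t_{-z-k}^*L$. So this nonzero subspace is stable under the theta group of $L^2$, and by irreducibility it is all of $H^0(B,L^2)$. \qed

\subsection{The flat connection}

Let $U\subset B$ be an open dense subset, stable under $G$ and under $-1$, over which $\pi$ is finite \'etale. Differentiation of functions of trace zero defines a $G$-invariant flat connection with finite monodromy on $(H\otimes L^{-1})|_U$.

\begin{lem}\label{lem:irreducible}
This connection has no nonzero proper horizontal subbundle that is stable under $G$.
\end{lem}

{\em Proof.} Since the monodromy on $U/G$ is finite, such a subbundle is the image of a horizontal $G$-equivariant projector. In terms of the values of a function on the sheets of $\pi$, this projector is given locally by one of finitely many constant matrices. So it preserves the functions that are bounded near $B\setminus U$, and by the Riemann extension theorem on $Y$ it extends to an equivariant endomorphism of $H\otimes L^{-1}$. By Schur's lemma it is a scalar. \qed

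\begin{prop}\label{prop:symmetry}
We have $c^{il}(f,g)=c^{li}(f,g)$ for all $f,g\in H$ and $i,l\in J$.
\end{prop}

{\em Proof.} We trivialize $L$ on $\bbC^n$ and normalize the trace of $\pi$ so that $\tr(1)=1$. Put
\[
 Q_{jk}\;=\;\tr(y_jy_k)
 \quad\textnormal{and}\quad
 W_{jk}\;=\;\tr(y_j\,dy_k-y_k\,dy_j).
\]
The second trace is that of a holomorphic section of $\Omega^1_Y\otimes L^2$, so $W_{jk}$ is a holomorphic section of $\Omega^1_B\otimes L^2$. Lemma~\ref{lem:parity} applies to the matrix $Q$ and to the coefficient of each $dz_\nu$ in the matrix $W$. Since $Q$ is symmetric, $W$ is skew-symmetric and $(-1)^*dz_\nu=-dz_\nu$, we get
\[
 (-1)^*Q_{jk}\;=\;Q_{-j,-k}
 \quad\textnormal{and}\quad
 (-1)^*W_{jk}\;=\;W_{-j,-k}.
\]
In the frame $(y_j)$ the connection has the matrix $\frac12Q^{-1}(dQ+W)$. It is therefore invariant under the involution $\iota:(z,e_j)\mapsto(-z,e_{-j})$ of the bundle $H\otimes L^{-1}$.

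Now consider the map $\mu:\Sym^2(H\otimes L^{-1})\to H\otimes L^{-1}$ which sends two functions to the trace-free part of their product. It is horizontal, hence so is its conjugate $\mu^\iota$. With $c^{il}_{jk}=c^{il}(e_j,e_k)$ we have
\[
 \mu(y_j,y_k)\;=\;\sum_{i,l}c^{il}_{jk}\,x_i\,y_l
 \quad\textnormal{and}\quad
 \mu^\iota(y_j,y_k)\;=\;\sum_{i,l}c^{-i,-l}_{-j,-k}\,x_i\,y_l .
\]
By equivariance, $c^{il}_{jk}$ vanishes unless $i+l=j+k$, and it does not change if the same element of $J$ is added to all four indices. Adding $j+k$, we find
\[
 c^{-i,-l}_{-j,-k}\;=\;c^{li}_{kj}\;=\;c^{li}_{jk}.
\]
So the coefficients of $\mu-\mu^\iota$ are skew-symmetric in $(i,l)$, and its image is killed by the nonzero map $H\otimes L^{-1}\to\scrO_B$ with $y_l\mapsto x_l$. Over $U$ this image is a horizontal $G$-stable subbundle. By lemma~\ref{lem:irreducible} it vanishes, which is the claim. \qed

\section{The degree of the Albanese map}\label{sec:bound}

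In this section we show that $\delta\leq 3$. We assume $\delta\geq2$ and denote by $\Sigma\subseteq\bbP(H^*)$ the closure of the image of $B$ under the rational map defined by $|L|$.

\subsection{The algebras in the fibers}\label{subsec:fibers}

For $p\in H^*$ and $f,g\in H$ put
\[
 f\circ_pg\;=\;\sum_{i,l}c^{il}(f,g)\,p(e_i)\,e_l\;\in\;H,
\]
and define a quadratic function of $p$ by
\[
 Q_p(f,g)\;=\;\frac{1}{\delta-1}\cdot\tr\bigl(h\mapsto f\circ_p(g\circ_ph)-(f\circ_pg)\circ_ph\bigr).
\]
Let $\scrA_p=\bbC\oplus H$ be the commutative algebra with unit $1\in \bbC$ and product
\[
 f\cdot g\;=\;Q_p(f,g)+f\circ_pg .
\]
Suppose that $p$ is the evaluation at a point $b\in B$, for some trivialization of the fiber of $L$. The trace-free part of the identity $(y_fy_g)y_h=y_f(y_gy_h)$ at $b$ reads
\[
 Q(f,g)(b)\,h+(f\circ_pg)\circ_ph\;=\;Q(g,h)(b)\,f+f\circ_p(g\circ_ph).
\]
Taking the trace in $h$ gives $Q(f,g)(b)=Q_p(f,g)$. So $Q(f,g)$ is a quadratic form in the $x_j$, and $\scrA_p$ is the fiber of $\pi_*\scrO_Y$ at $b$. By continuity, for every $[p]\in\Sigma$ the algebra $\scrA_p$ is associative, and multiplication by any $f\in H$ has trace zero on it. These algebras are the fibers of a sheaf of algebras
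\[
 \scrA\;=\;\scrO_\Sigma\oplus\bigl(H\otimes\scrO_\Sigma(-1)\bigr).
\]
Proposition~\ref{prop:symmetry} turns relations in a single one of them into global relations on $Y$:

\begin{lem}\label{lem:dictionary}
For $p,r\in H^*$ and $f,\alpha,\beta\in H$, the identity
\[
 w_p\cdot(x_\alpha+y_\beta)\;=\;w_r\cdot x_f
\]
holds on $Y$ if and only if $p(\beta)=0$ and $\beta\circ_pg+p(g)\alpha=r(g)f$ for all $g\in H$.
\end{lem}

{\em Proof.} View both sides as functionals on $\pi_*\scrO_Y$ and use~\eqref{eq:pairing}. Evaluation on $1$ gives the condition $p(\beta)=0$. Evaluation on $y_g$ gives
\[
 p(g)\,x_\alpha+\sum_{i,l}c^{il}(\beta,g)\,p(e_l)\,x_i\;=\;r(g)\,x_f,
\]
and by proposition~\ref{prop:symmetry} the sum is equal to $x_{\beta\circ_pg}$. \qed

\subsection{Special points}

We call a point $[f]\in\bbP(H)$ {\em special} if there exists $[p]\in\Sigma$ such that $p(f)=0$ and the line $\bbC f$ is an ideal of $\scrA_p$. We count these points in two ways.

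\begin{lem}\label{lem:many}
If $\dim\Sigma\geq3$, then there are uncountably many special points.
\end{lem}

{\em Proof.} The one-dimensional ideals of the algebras $\scrA_p$ form a closed subset of the projective bundle $\bbP(\scrA)$. A general point $s\in Y$ defines such an ideal, consisting of the functions on its fiber that are supported at $s$. Let $I\subset\bbP(\scrA)$ be the closure of the image of this rational map. It is irreducible and dominates $\Sigma$, so $\dim I\geq3$.

The line of constants is never an ideal. Hence the projection away from it is a finite morphism
\[
 \rho:\quad I\;\longrightarrow\;\Sigma\times\bbP(H),\qquad\bigl([p],\,\bbC\cdot(\lambda+f)\bigr)\;\mapsto\;([p],[f]),
\]
where $\lambda\in\bbC$ and $f\in H$. The tautological line bundle on $I$ is $\rho^*\scrO(-1,-1)$, so $\lambda$ and $p(f)$ are sections of the ample line bundle $\rho^*\scrO(1,1)$. Let $I_0\subseteq I$ be their common zero locus. Its image in $\bbP(H)$ is closed and consists of special points.

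The map $I\to\bbP(H)$ is not constant, since the trace-free parts of the idempotents in an \'etale fiber span $H$. So the preimage in $I$ of any hyperplane of $\bbP(H)$ is nonempty of dimension at least two, and by ampleness it meets $I_0$. Thus the image of $I_0$ meets every hyperplane and has positive dimension. \qed

\begin{prop}\label{prop:few}
If $\delta\geq4$, then there are at most countably many special points.
\end{prop}

{\em Proof.} Let $[f]$ be special, with $p$ as in the definition. There is a linear form $p'\in H^*$ such that
\[
 f\cdot g\;=\;p'(g)f\quad\textnormal{in $\scrA_p$ for all $g\in H$}.
\]
Here $p'(f)$ is the trace of multiplication by $f$, so it vanishes and $f^2=0$. Lemma~\ref{lem:dictionary} gives $w_py_f=w_{p'}x_f$. In other words, the rational function
\[
 \xi_f\;=\;y_f/x_f\;=\;w_{p'}/w_p
\]
on $Y$ can be written in two ways. It is nonzero of trace zero, so it is not a pullback from $B$. In particular $p$ and $p'$ are linearly independent. Let $M_f$ be the line bundle of the polar divisor of $\xi_f$, and write $\xi_f=m_1/m_0$ with sections $m_0,m_1\in H^0(Y,M_f)$ whose divisors have no common component. Then there are holomorphic sections $z$ of $L\otimes M_f^{-1}$ and $z'$ of $\omega_Y\otimes L^{-1}\otimes M_f^{-1}$ with
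\[
 x_f=m_0z,\qquad y_f=m_1z,\qquad w_p=m_0z',\qquad w_{p'}=m_1z'.
\]

\smallskip
{\em Step 1. The sections $m_0,m_1$ span $H^0(Y,M_f)$.} Let $m$ be any section of $M_f$. By lemma~\ref{lem:sections} we can write $mz=x_\alpha+y_\beta$ and $mz'=w_r$, and then $w_p(x_\alpha+y_\beta)=w_rx_f$. Put $N=\ker(p)\subset H$. Lemma~\ref{lem:dictionary} shows that in $\scrA_p$ we have
\[
 \beta\cdot g\;=\;Q_p(\beta,g)+r(g)f\quad\textnormal{for all}\quad g\in N.
\]
Suppose that $Q_p(\beta,g)\neq0$ for some $g\in N$. Since $f$ is nilpotent, $\beta\cdot g$ and hence $\beta$ is then a unit. So multiplication by $\beta$ embeds $N$ into $\bbC\oplus\bbC f$, which is impossible because $\dim N=\delta-1\geq3$. Therefore $\beta\cdot g=r(g)f$ for all $g\in N$. The identity $(\beta\cdot g)\cdot h=(\beta\cdot h)\cdot g$ now gives
\[
 r(g)\,p'(h)\;=\;r(h)\,p'(g)\quad\textnormal{for all}\quad g,h\in N.
\]
As $p'|_N\neq0$, the form $r$ is a linear combination of $p$ and $p'$. Dividing $w_r$ by $z'$, we see that $m$ is a linear combination of $m_0$ and $m_1$.

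\smallskip
{\em Step 2. If $[g]$ is special and $M_g$ is algebraically equivalent to $M_f$, then}
\begin{equation}\label{eq:moebius}
 \xi_g\;=\;\frac{\gamma_{11}\xi_f+\gamma_{12}}{\gamma_{21}\xi_f+\gamma_{22}}
 \quad\textit{for some}\quad\gamma\in GL_2(\bbC).
\end{equation}
Indeed, by lemma~\ref{lem:sections} we have $M_g\simeq M_f\otimes\eta$ for some $\eta\in\Pic^0(B)$. Multiplying the sections of $M_g$ by $z$, we can write $\xi_g$ as a quotient of two elements of $H^0(Y,L\otimes\eta)$. Since $\xi_g$ is not a pullback from $B$, the same lemma shows that $\eta$ is trivial. So $\xi_g$ is a quotient of two independent sections of $M_f$, and step 1 applies.

\smallskip
{\em Step 3. If moreover $[g]\neq[f]$, then $\gamma$ has trace zero.} Clearing denominators in~\eqref{eq:moebius} gives
\[
 \gamma_{21}\,y_fy_g+\gamma_{22}\,x_fy_g-\gamma_{11}\,x_gy_f-\gamma_{12}\,x_fx_g\;=\;0.
\]
The trace-free part of this equation is
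\[
 \gamma_{21}\,c(f,g)+\gamma_{22}\,f\otimes g-\gamma_{11}\,g\otimes f\;=\;0\quad\textnormal{in}\quad H\otimes H.
\]
By proposition~\ref{prop:symmetry} the first term is symmetric, so $(\gamma_{11}+\gamma_{22})\,f\wedge g=0$.

\smallskip
To conclude, let $[f_1],\dots,[f_k]$ be distinct special points whose line bundles are all algebraically equivalent, and write $\xi_{f_i}=\gamma_i(\xi_{f_1})$ as in step 2. By step 3 we have $\tr(\gamma_i\gamma_j^{-1})=0$ for $i\neq j$, while this trace is $2$ for $i=j$. So the $2\times2$ matrices $\gamma_i$ are linearly independent and $k\leq4$. Since the N\'eron-Severi group of $Y$ is countable, the claim follows. \qed

\subsection{Linear series with small image}

It remains to deal with the case $\dim\Sigma\leq2$. This has nothing to do with the cover:

\begin{lem}\label{lem:image}
Let $L$ be an ample line bundle on a simple abelian variety $B$ of dimension $n\geq3$, and put $H=H^0(B,L)$. If the closure $\Sigma\subseteq\bbP(H^*)$ of the image of $B$ has dimension at most two, then $\Sigma=\bbP(H^*)$.
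\end{lem}

{\em Proof.} We keep the notations $\delta$ and $G$ and may assume $m=\dim\Sigma\in\{1,2\}$. Let $S\to\Sigma$ be a $G$-equivariant resolution. The rational map $B\dashrightarrow S\to\Alb(S)$ extends to a morphism with fibers of positive dimension. It is constant since $B$ is simple, so $H^1(S,\scrO_S)=0$.

We claim that also $H^0(S,\omega_S(1))=0$. The map $B\dashrightarrow S$ is defined in codimension one, so pullback gives an embedding
\[
 H^0(S,\omega_S(1))\;\hookrightarrow\;H^0(B,\Omega_B^m\otimes L)\;=\;H^0(B,\Omega^m_B)\otimes H
\]
of representations of the theta group. If the image is nonzero, then by Schur's lemma it contains $\omega\otimes H$ for some translation invariant form $\omega\neq0$. At a general point the kernel of $\omega$ is the tangent space to the fiber of $B\dashrightarrow S$. So the components of a general fiber have constant tangent spaces, and their closures are translates of an abelian subvariety of dimension $n-m$. This contradicts the simplicity of $B$.

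If $m=1$, it follows that $S\simeq\bbP^1$ and that $\scrO_S(1)$ has degree one, so we are done. If $m=2$, let $C\subset S$ be the preimage of a general hyperplane. It is smooth and irreducible, and the exact sequence
\[
 0=H^0(S,\omega_S(1))\;\longrightarrow\;H^0(C,\omega_C)\;\longrightarrow\;H^1(S,\omega_S)=0
\]
shows that it is rational. Hence $\deg\Sigma+2=h^0(S,\scrO_S(1))\leq\delta$. So $\Sigma$ is a surface of minimal degree: a plane, the Veronese surface, or a rational normal scroll, possibly a cone~\cite{EH}. In the last two cases we can write
\[
 L\;\simeq\;L_1\otimes L_2
 \quad\textnormal{with}\quad h^0(L_1),\,h^0(L_2)\;\geq\;2
 \quad\textnormal{and}\quad h^0(L_1)+h^0(L_2)\;\geq\;\delta .
\]
Indeed, take for $L_1$ the pullback of the net of conics, respectively of the pencil of lines. A conic on the Veronese surface lies on three independent hyperplanes, and a line lies on $\delta-2$ of them. Since $B$ is simple, both $L_i$ are ample. So $L^n>L_1^n+L_2^n$, and Riemann-Roch gives the contradiction $\delta>h^0(L_1)+h^0(L_2)$. \qed

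\begin{thm}\label{thm:bound}
We have $\delta\leq3$ and $\Sigma=\bbP(H^*)$.
\end{thm}

{\em Proof.} If $\dim\Sigma\geq3$, then $\delta\geq4$ and lemma~\ref{lem:many} contradicts proposition~\ref{prop:few}. So $\dim\Sigma\leq2$, and lemma~\ref{lem:image} applies. \qed

\section{Covers of degree at most four}\label{sec:equations}

For $\delta\in\{2,3\}$ we put $k=5-\delta$. This is the degree of the partial derivatives of the form $F$ from the introduction, and it satisfies $k\equiv-1\bmod\delta$.

\subsection{Proof of the main theorem}\label{subsec:proofmain}

If $\delta=1$, then $L$ is a principal polarization, $A=B$ and $a_*\scrO_X=\scrO_A\oplus L^{-1}$. The double cover defined by this algebra is normal, so its branch divisor is reduced and we are in case (b).

Now let $\delta\in\{2,3\}$. By theorem~\ref{thm:bound} the $x_j$ are algebraically independent, and by section~\ref{subsec:fibers} the terms $Q(f,g)$ in~\eqref{eq:table} are polynomials in them. So the graded ring generated by $H^0(Y,L)$ is a free module over $\bbC[x_j\mid j\in J]$, with basis $1$ and the $y_j$. It is the coordinate ring of the closure
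\[
 T\;\subset\;\bbP^{2\delta-1}
\]
of the image of $Y$. Thus the linear projection $\tau:T\to\bbP(H^*)$ is a finite morphism of degree $\delta+1$, and $Y$ is $G$-equivariantly birational to the pullback of $\tau$ under $B\dashrightarrow\bbP(H^*)$.

The variety $T$ is irreducible and nondegenerate of codimension $\delta$ and degree $\delta+1$, so it has minimal degree. For $\delta=2$ it is a twisted cubic. For $\delta=3$ it is the Veronese surface or a quartic scroll. In the second case $G\simeq(\bbZ/3)^2$ would act on the base $\bbP^1$ of the unique ruling through a cyclic group, so it would preserve a line on $T$. This is impossible because the representation $(H\oplus H)^*$ has no subrepresentation of dimension two. Hence in both cases $T\simeq\bbP^{\delta-1}$, embedded by the forms of degree $k$.

Lift the two generators of $G$ to operators of order $\delta$ on the linear forms of this $\bbP^{\delta-1}$. Since $k$ is prime to $\delta$, we can multiply the lifts by $\delta$-th roots of unity so that on the forms $\tau^*x_j$ they induce exactly the operators from the introduction. Their commutator is a $\delta$-th root of unity, and as $k\equiv-1$ it is inverse to the commutator on the $\tau^*x_j$. So in suitable coordinates the lifts are $w_j\mapsto w_{j+1}$ and $w_j\mapsto\zeta^{-j}w_j$. The form $\tau^*x_0$ is invariant under the second one, hence
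\[
 \tau^*x_0\;=\;
 \begin{cases}
 \;\alpha\,w_0^3+\beta\,w_0w_1^2&\textnormal{for $\delta=2$},\\
 \;\alpha\,w_0^2+\beta\,w_1w_2&\textnormal{for $\delta=3$}
 \end{cases}
\]
with $\alpha,\beta\in\bbC$, and the other $\tau^*x_j$ arise by shifting indices. These forms have no common zero. So $\alpha\neq0$, and $\tau=\nabla F$ for a nonsingular form $F$ as in the introduction. Therefore $X=Y/G$ is birational to $X(L,F)$, and theorem~\ref{thm:main} follows. \qed

\subsection{Proof of the converse}

In case (a) the theta divisor is normal with rational singularities~\cite[th.~1]{EL}, so theorem~\ref{thm:converse} follows from the cohomology of the sequence $0\to\scrO(-\Theta)\to\scrO\to\scrO_\Theta\to0$ and its twists by $\Pic^0$.

In cases (c) and (d) consider the ring $R=\bigoplus_{i\geq0}\bbC[w]_{ik}$. It is Cohen-Macaulay and finite over the polynomial ring in the partial derivatives of $F$, hence free of rank $\delta+1$ over this ring. Since $\dim R_1=2\delta$, it has a basis consisting of $1$ and $\delta$ elements of degree one and trace zero. Substituting $x_j$ for $\partial F/\partial w_j$, we obtain a $G$-equivariant sheaf of algebras $\scrO_B\oplus(H\otimes L^{-1})$, which is generically \'etale by lemma~\ref{lem:image}. It descends to a sheaf of algebras
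\[
 \scrO_A\oplus\scrE\quad\textnormal{on}\quad A\;=\;B/G,
\]
whose spectrum $\bar X$ is reduced and contains $X(L,F)$ as an open dense subset. In case (b) we use the same notation with $B=A$, $L=\scrO_A(\Theta)$ and $\scrE=L^{-1}$. Let $X\to\bar X$ be a resolution, which a priori may be disconnected, and let $a:X\to A$ be the induced map. Then
\[
 a_*\omega_X\;=\;\scrO_A\oplus\scrF\quad\textnormal{with}\quad\scrF\;\subseteq\;\scrE^\vee .
\]
For all $\eta\in\Pic^0(A)$ the bundle $\scrE^\vee\otimes\eta$ has no higher cohomology and Euler characteristic one. For general $\eta$, generic vanishing therefore gives
\[
 \chi(\omega_X)\;=\;h^0(A,\scrF\otimes\eta)\;\in\;\{0,1\}.
\]

Suppose that $\chi(\omega_X)=0$. Since $A$ is simple, all the loci $V^i(\scrF)$ with $i\geq0$ are then finite. By section~\ref{subsec:gv} the transform of $\bfD\scrF$ is a shift of a sheaf of finite length, so $a_*\scrO_X$ is a homogeneous vector bundle. Its discriminant divisor is numerically trivial and hence empty, so the normalization of $\bar X$ is \'etale over $A$. In case (b) this is absurd. In the other two cases we get an isogeny $B'\to B$ of degree $e\leq\delta+1$ such that $B'\dashrightarrow\bbP(H^*)$ factors through $\nabla F$. The dominant map $B'\dashrightarrow\bbP^{\delta-1}$ in this factorization is given by an ample line bundle $N$ with $h^0(N)\geq\delta$, and $L\otimes N^{-k}$ is effective, hence nef on $B'$. Thus
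\[
 e\cdot\delta\;=\;h^0(B',L)\;\geq\;k^n\cdot h^0(B',N)\;\geq\;8\delta,
\]
which contradicts $e\leq4$.

So $\chi(\omega_X)=1$, and for general $\eta$ all sections of $\scrE^\vee\otimes\eta$ lie in $\scrF\otimes\eta$. Together these sections generate $\scrE^\vee$. Indeed, its pullback to $B$ is $H^*\otimes L$, and any given point of $B$ lies outside the base locus of a general twist of $L$. It follows that $\scrF=\scrE^\vee$, and by duality
\[
 Ra_*\scrO_X\;\simeq\;\scrO_A\oplus\scrE .
\]
Hence $H^i(X,a^*\eta)=H^i(A,\eta)$ for all $i<n$ and all $\eta\in\Pic^0(A)$. This shows that $X$ is connected, that $a$ is its Albanese map, and that $X\times_A\tilde A$ has irregularity $n$ for every isogeny $\tilde A\to A$. All these covers have a simple Albanese variety and a generically finite Albanese map, so none of them maps onto a curve of positive genus. This proves theorem~\ref{thm:converse}. \qed

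\begin{thebibliography}{99}

\bibitem{AC}
Alessandro, M. and Catanese, F., \emph{On the components of the Main Stream of the moduli space of surfaces of general type with $p_g=q=2$}, arXiv:2212.14872.

\bibitem{BLNP}
Barja, M. A., Lahoz, M., Naranjo, J. C. and Pareschi, G., \emph{On the bicanonical map of irregular varieties}, J. Alg. Geom. \textbf{21} (2012), 445--471.

\bibitem{BL}
Birkenhake, C. and Lange, H., \emph{Complex abelian varieties}, second edition, Springer Verlag, 2004.

\bibitem{CH}
Chen, J. A. and Hacon, C. D., \emph{A surface of general type with $p_g=q=2$ and $K^2=5$}, Pacific J. Math. \textbf{223} (2006), 219--228.

\bibitem{DJZ}
Du, J., Jiang, Z. and Zhang, G., \emph{Cohomological rank functions and surfaces of general type with $p_g=q=2$}, arXiv:2309.05097.

\bibitem{EL}
Ein, L. and Lazarsfeld, R., \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

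\bibitem{EH}
Eisenbud, D. and Harris, J., \emph{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. \textbf{46}, part 1 (1987), 3--13.

\bibitem{GL1}
Green, M. and Lazarsfeld, R., \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987), 389--407.

\bibitem{GL2}
Green, M. and Lazarsfeld, R., \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. \textbf{4} (1991), 87--103.

\bibitem{HP1}
Hacon, C. D. and Pardini, R., \emph{On the birational geometry of varieties of maximal Albanese dimension}, J. Reine Angew. Math. \textbf{546} (2002), 177--199.

\bibitem{HP2}
Hacon, C. D. and Pardini, R., \emph{Birational characterization of products of curves of genus 2}, Math. Res. Lett. \textbf{12} (2005), 129--140.

\bibitem{Horrocks}
Horrocks, G., \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. \textbf{14} (1964), 689--713.

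\bibitem{JLT}
Jiang, Z., Lahoz, M. and Tirabassi, S., \emph{Characterization of products of theta divisors}, Compos. Math. \textbf{150} (2014), 1384--1412.

\bibitem{LP}
Lazarsfeld, R. and Popa, M., \emph{Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. \textbf{182} (2010), 605--633.

\bibitem{Mukai}
Mukai, S., \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

\bibitem{PaPo}
Pareschi, G. and Popa, M., \emph{Strong generic vanishing and a higher-dimensional Castelnuovo-de Franchis inequality}, Duke Math. J. \textbf{150} (2009), 269--285.

\bibitem{PP3}
Penegini, M. and Polizzi, F., \emph{On surfaces with $p_g=q=2$, $K^2=5$ and Albanese map of degree 3}, Osaka J. Math. \textbf{50} (2013), 643--686.

\bibitem{PP4}
Penegini, M. and Polizzi, F., \emph{A new family of surfaces with $p_g=q=2$ and $K^2=6$ whose Albanese map has degree 4}, J. London Math. Soc. \textbf{90} (2014), 741--762.

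\bibitem{Simpson}
Simpson, C., \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 361--401.

\bibitem{Zhang}
Zhang, L., \emph{On the bicanonical maps of primitive varieties with $q(X)=\dim(X)$: the degree and the Euler number}, arXiv:1210.2060.

\end{thebibliography}

\end{document}
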